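\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnv}[thm]{Convention}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ld}{\lambda}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\N}{{\mathbb{Z}}_{> 0}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\rt}{\rtimes_{\mathrm{r}}}
\newcommand{\I}{\infty}

\title[Radius of comparison and nonamenable groups]{The radius of comparison
of crossed products by nonamenable groups}
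\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $G$ be a countable exact group acting minimally on a compact metrizable
space~$X$, and suppose that the action has a free finite dimensional factor.
When $G$ is infinite and amenable, the radius of comparison of the crossed
product is known to be half the mean dimension. We prove that when $G$ is not
amenable, $C (X) \rt G$ has strict comparison, however large $X$ is. It is pure,
and it is either purely infinite or has stable rank one. Thus an infinite exact
group is amenable if and only if it has such an action with positive radius of
comparison.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec_Intro}

The radius of comparison $\rc (A)$ of a unital C*-algebra, defined
in~\cite{Tms}, measures how large a gap between the ranks of two positive
elements is needed to force Cuntz subequivalence. It is meant to be a
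noncommutative covering dimension, and for commutative algebras it is one. The
bound $\rc (C (X)) \leq \frac{1}{2} \dim (X)$ is classical, and
Phillips~\cite{Phl}, following the cohomological estimate of~\cite{EN13}, proved
that $\rc (C (X)) \geq \frac{1}{2} (\dim (X) - 7)$.

The simple C*-algebras for which one would most like such a formula are crossed
products. Phillips and Toms conjectured that
\begin{equation}\label{Eq_PT}
\rc (C (X) \rtimes G) = \tfrac{1}{2} \mdim (X, G)
\end{equation}
for free minimal actions of countably infinite amenable groups. After the
examples of Giol and Kerr~\cite{GK}, the lower bounds of Hirshberg and
Phillips~\cite{HP}, and the upper bound of Niu~\cite{Niu}, this was proved for
$G = \Z$ in~\cite{OAI}. Elliott and Niu~\cite{EN26} extended it to actions with
the uniform Rokhlin property and Cuntz comparison of open sets. By the theorem
of Glasner and Liu~\cite{GlL}, these include all minimal actions of amenable
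groups which have a free finite dimensional factor.

What does the radius of comparison measure when $G$ is not amenable? The
construction of Giol and Kerr can be imitated for any group, and sofic groups
have a theory of mean dimension~\cite{Li}, so one might expect an analog
of~(\ref{Eq_PT}). We show that the dimension disappears instead. Let $G$ be exact
and not amenable, and let $G$ act minimally on~$X$ with a free finite dimensional
factor. We prove (Theorem~\ref{T_Main}) that positive matrices $a$ and $b \neq 0$
over $C (X) \rt G$ satisfy
\begin{equation}\label{Eq_SC}
d_{\mu} (a) < d_{\mu} (b)
\ \text{for all invariant probability measures $\mu$}
\quad \Longrightarrow \quad a \precsim b.
\end{equation}
Nothing is assumed about the size of~$X$, the existence of invariant measures,
or dynamical comparison. It follows that the crossed product is pure, and is
purely infinite or has stable rank one (Corollary~\ref{C_Pure}). Together with
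the amenable case, this computes the radius of comparison for all such actions
of infinite exact groups which have an invariant measure
(Corollary~\ref{C_Formula}):
\begin{equation}\label{Eq_Formula}
\rc (C (X) \rt G) =
\begin{cases}
\frac{1}{2} \mdim (X, G) & \text{if $G$ is amenable}, \\
0 & \text{if $G$ is not amenable}.
\end{cases}
\end{equation}

Both cases are illustrated by one construction. For each countably infinite
group $G$ and each~$d$, Example~\ref{E_Holes} gives a minimal action, with an
invariant measure and a free Cantor factor~$Z$, on a closed subset of
$Z \times ([0, 1]^d)^G$ in which half of the coordinates can be varied
independently. If $G$ is amenable, the radius of comparison is at least $d / 4$.
If $G$ is exact and not amenable, it is zero. Minimality is essential here. The
full shift on $(\C P^N)^G$, multiplied by~$Z$, gives radius of comparison at least
$N - 1$ for every group (Remark~\ref{R_Min}).

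The closest earlier work on nonamenable groups is of two kinds. Amrutam, Gao,
Kunnawalkam Elayavalli, and Patchell~\cite{AGKP} and Ozawa~\cite{Oz25} proved
strict comparison for many reduced group C*-algebras by means of Robert's
selflessness~\cite{Rob}, and Bell~\cite{Bell} treats some crossed products in this
way. Gardella, Geffen, Kranz, and Naryshkin~\cite{GGKN} proved dynamical
comparison for amenable minimal actions of groups with paradoxical towers. These
methods rely on ping-pong or a similar form of freeness in the group, while our
groups need not contain free subgroups. A purely dynamical route is also
doubtful, since Boldrini and Prasad~\cite{BP} found topologically free minimal
Cantor actions without dynamical comparison.

Our proof starts from Haagerup's observation~\cite{Haa} that an inequality
between traces can be implemented by an operator valued circular element. Such
an element is naturally an operator on a tree. We produce the trees on the orbits
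of the action, by sampling edges sparsely from a random walk with small spectral
radius, as in the use of percolation by Gaboriau and Lyons~\cite{GL}. The lower
bound for our operator then uses only the shape of the tree and the diagonal
entries of the two elements being compared. It does not matter how many parameters
these elements depend on, and this is why no Euler class obstruction survives.
Continuity allows us to exclude only short cycles, and exactness shows that this is
enough. (For the interplay of exactness, girth, and norm localization,
see~\cite{Sak, Wil}.)

We do not settle~(\ref{Eq_PT}) for general amenable groups. We also do not know
whether~(\ref{Eq_SC}) holds without exactness, or for free minimal actions with no
free finite dimensional factor.

Each of our three hypotheses enters through a standard result. We write $\ld$ for
the left regular representation. A closed subset of a free $G$-space is
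\emph{thin} if there is $N$ such that it meets every orbit in at most $N$ points.

\begin{thm}\label{T_Std}
Let $G$ be a countably infinite group.
\begin{enumerate}
\item\label{I_Kes}
(Kesten~\cite{Kes}.) If $G$ is not amenable, then for every $\rho > 0$ there is a
finitely supported symmetric probability measure $P$ on $G$ with
$\| \ld (P) \| \leq \rho$.
\item\label{I_Oz}
(Ozawa~\cite{Oz00}; see Theorem~5.1.6 of~\cite{BO}.) If $G$ is exact, $K \subset G$
is finite, and $\dt > 0$, then there are a finite set $F \subset G$ and unit
vectors $\eta_g \in \ell^2 (G)$, supported in $F g$, such that
$\| \eta_g - \eta_{k g} \| < \dt$ for $g \in G$ and $k \in K$.
\item\label{I_Sz}
(Szab\'o, Theorem~3.8 of~\cite{Sz}.) If $G$ acts freely on a finite dimensional
compact metrizable space, then every point has arbitrarily small open
neighborhoods with thin boundary.
\end{enumerate}
\end{thm}

\section{Comparing small closed sets}\label{Sec_Small}

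In this section we show that a closed subset of the factor which is small for
every invariant measure is small in the sense of Cuntz comparison
(Proposition~\ref{P_Small}). This will absorb the defects in our main
construction. Nonamenability is not needed yet.

\begin{cnv}\label{Cv_Setting}
From now on, $G$ is a countably infinite exact group acting minimally on a compact
metrizable space~$X$, and $\pi \colon X \to Z$ is an equivariant continuous
surjection onto a finite dimensional compact metrizable space on which $G$ acts
freely. Thus both actions are free and minimal, neither space has isolated points,
and $\pi$ maps each orbit bijectively to an orbit.

Set $A = C (X) \rt G$, which contains $C (Z) \rt G$. We write $u_g$ for the
canonical unitaries and $E \colon A \to C (X)$ for the conditional expectation. For
$Y = X$ or $Y = Z$, let $M_G (Y)$ be the compact, possibly empty, set of invariant
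probability measures. For $\mu \in M_G (X)$, set
$\tau_{\mu} (a) = \sum_i \int E (a_{i i}) \, d \mu$ on $M_{\I} (A)$, and let
$d_{\mu}$ be the associated dimension function.

Set $[m] = \{ 1, \ldots, m \}$. We represent $M_m (A)$ faithfully on
$\ell^2 (X \times [m])$, with functions acting by multiplication and
$u_g \dt_{(x, i)} = \dt_{(g x, i)}$. An operator $T$ on this space has entries
$T (v, w) = \langle T \dt_w, \dt_v \rangle$. For $T \in M_m (A)$, the diagonal entry
at $(x, i)$ is $E (T_{i i}) (x)$. We say that $T$ has \emph{propagation in}
$K \subset G$ if $T ((x, i), (y, j)) = 0$ unless $x \in K y$. The same conventions
apply to~$Z$.
\end{cnv}

We use the basic properties of Cuntz subequivalence from Section~2 of~\cite{Ror}
without further comment.

For $S \subset G$, a subset $Y$ of $X$ or $Z$ is \emph{$S$-separated} if
$g Y \cap Y = \varnothing$ for all $g \in S \setminus \{ 1 \}$. A Borel subset of $Z$
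is \emph{tame} if its boundary is thin. A function on $Z$ is tame if it has finitely
many values and its level sets are tame. Thin sets are null for all invariant
measures, and tame sets form an invariant Boolean algebra. So a function computed
by a fixed rule from finitely many translates of tame functions is tame, and a tame
function is locally constant off a thin set. By
Theorem~\ref{T_Std}(\ref{I_Sz}), closed sets have arbitrarily small tame open
neighborhoods, continuous functions are uniform limits of tame functions, and for
each finite $S$ there is a finite partition of $Z$ into $S$-separated tame sets. (If
$Z$ is zero dimensional, the reader can replace ``tame'' by ``clopen'' and ``thin''
by ``empty''.)

\begin{lem}\label{L_Transport}
Let $Y$ be $X$ or~$Z$. Let $\af, \bt \in C (Y)_{+}$ satisfy $\bt \neq 0$ and
$\int \af \, d \mu < \int \bt \, d \mu$ for all $\mu \in M_G (Y)$. Then there are a
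finite set $K \subset G$ and a continuous partition of unity $(\rho_g)_{g \in K}$
on~$Y$ such that
\[
\af (y) < \sum_{g \in K} (\rho_g \bt) (g^{-1} y)
\]
for all $y \in Y$.
\end{lem}

\begin{proof}
The functions which occur on the right form a convex set. If the conclusion fails,
the Hahn--Banach Theorem gives a probability measure $\nu$ such that
$\sum_{g} \int \rho_g \bt \, d (g^{-1} \nu) \leq \int \af \, d \nu$ for all choices
of $K$ and $(\rho_g)$. Let $\nu_K$ be the supremum of the measures $g^{-1} \nu$ for
$g \in K$. Taking the supremum over partitions of unity gives
$\int \bt \, d \nu_K \leq \int \af \, d \nu$ for every finite~$K$.

Since $h \nu_K = \nu_{K h^{-1}}$, the same bound holds for every translate
of~$\bt$. By minimality, some finite sum of translates of $\bt$ is strictly
positive. So the masses $\nu_K (Y)$ are bounded, and $\mu = \sup_K \nu_K$ is a
finite invariant measure with $\mu \geq \nu$. Then
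$\int \bt \, d \mu \leq \int \af \, d \nu \leq \int \af \, d \mu$, a contradiction.
\end{proof}

The next lemma is a form of operator norm localization. It is our only use of
exactness.

\begin{lem}\label{L_Local}
Let $K \subset G$ be finite and let $R, \dt > 0$. There is $s \in \N$ with the
following property. Let $T$ be a selfadjoint operator on $\ell^2 (X \times [m])$ or
$\ell^2 (Z \times [m])$ with propagation in~$K$ and $\| T \| \leq R$. Suppose that
$\langle T \xi, \xi \rangle \geq 0$ whenever $\xi$ is supported in $Y \times [m]$ for
some set $Y$ with $| Y | \leq s$. Then $T \geq - \dt$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{T_Std}(\ref{I_Oz}) with $\dt / (R | K |)$ in place of~$\dt$, and
set $s = | F |$. We may assume $\eta_g \geq 0$. It is enough to consider one orbit,
which we identify with~$G$. Set $\chi_t (g) = \eta_g (t)$. Then
$\sum_t \chi_t^2 = 1$ and $\chi_t$ is supported in $F^{-1} t$, so
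$T' = \sum_t \chi_t T \chi_t$ is positive. Its $(g, h)$ block is
$\langle \eta_g, \eta_h \rangle$ times that of~$T$. Thus $T - T'$ is a sum of
$| K |$ block weighted shifts, each of norm at most $\dt / | K |$.
\end{proof}

For a closed set $C \subset Z$ and $h \in C (X)_{+}$, write $C \prec h$ if there is
a continuous function $\psi \colon Z \to [0, 1]$, equal to~$1$ on a neighborhood
of~$C$, such that $\psi \precsim h$ in~$A$. To \emph{split} a nonzero $h$ is to
choose finitely many orthogonal nonzero functions $h_j \in C (X)_{+}$ with
$h_j \leq h$. If $C_j \prec h_j$ for all~$j$, then $\bigcup_j C_j \prec h$.

\begin{lem}\label{L_Thin}
Let $h \in C (X)_{+}$ be nonzero.
\begin{enumerate}
\item\label{I_Sep}
There is a finite set $S \subset G$ such that $C \prec h$ for every closed
$S$-separated set $C \subset Z$.
\item\label{I_Thin}
If $C \subset Z$ is thin, then $C \prec h$.
\end{enumerate}
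\end{lem}

\begin{proof}
For~(\ref{I_Sep}), choose a finite set $M$ such that $\sum_{g \in M} h \circ g$ is
strictly positive, and set $S = M^{-1} M$. Given~$C$, choose $\psi$ equal to~$1$
near~$C$ and with $S$-separated support. With $y = \sum_{g \in M} u_g \psi^{1/2}$, we
have $y^* h y = \psi \sum_{g \in M} h \circ g$. So $\psi \precsim h$.

We prove~(\ref{I_Thin}), for all $h$ at once, by induction on $n = \dim (C)$,
starting with the empty set. Suppose $C$ meets each orbit in at most $N$ points.
Split $h$ into $h_0, h_1, \ldots, h_N$, and choose a symmetric finite set $S \ni 1$
as in~(\ref{I_Sep}) for all of $h_1, \ldots, h_N$. By compactness, $C$ has a
neighborhood which meets each set $S z$ in at most $N$ points. We have
$\dim (G C) = n$ by the countable sum theorem. So the separation theorem
(see Section~1.5 of~\cite{Eng}) gives $S$-separated open subsets $Y_1, \ldots, Y_r$
of this neighborhood which cover~$C$ and satisfy
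$\dim (\partial Y_j \cap G C) < n$.

Color the points of $Y_1$, then those of $Y_2 \setminus Y_1$, and so on, giving $z$
the least color in $[N]$ not yet used in $S z$. The color classes are
$S$-separated, and their boundaries lie in a finite union $B$ of translates of the
sets $\partial Y_j$. The set $C \cap B$ is thin and has dimension less than~$n$. By
induction it has an open neighborhood $U$ with $\overline{U} \prec h_0$. The coloring
is locally constant on $C \setminus U$, so this set is a union of $N$ closed
$S$-separated sets. Now apply~(\ref{I_Sep}).
\end{proof}

The next proof uses the familiar device of shifting a fractional matching around
cycles until its support has none. (See~\cite{BKS} for its use in measurable
combinatorics.)

\begin{prp}\label{P_Small}
Let $h \in C (X)_{+}$ be nonzero and let $m \in \N$. There is $\ep > 0$ with the
following property. If $C \subset Z$ is closed and $\mu (C) < \ep$ for all
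$\mu \in M_G (Z)$, then there is a continuous function $\psi \colon Z \to [0, 1]$,
equal to~$1$ on a neighborhood of~$C$, such that $\psi \otimes 1_m \precsim h$.
\end{prp}

\begin{proof}
By splitting $h$ into $m$ pieces and taking the minimum of the resulting
functions, we may assume $m = 1$. Split $h$ into $h_1$ and~$h_2$. By
Lemma~\ref{L_Thin}(\ref{I_Sep}), there are continuous functions
$\bt, \psi_1 \colon Z \to [0, 1]$ with $\bt \neq 0$, $\psi_1 \bt = \bt$, and
$\psi_1 \precsim h_1$. By minimality there is $\ep > 0$ such that
$\int \bt \, d \mu \geq 5 \ep$ for all $\mu \in M_G (Z)$.

Let $C$ be as in the statement. Since $M_G (Z)$ is compact, there are a tame open
set $W \supset C$ and a continuous function $\af \colon Z \to [0, 1]$, equal to~$1$
on~$W$, such that $\int \af \, d \mu < \ep$ for all $\mu \in M_G (Z)$. Apply
Lemma~\ref{L_Transport} to $5 \af$ and~$\bt$. Choose tame functions $\bt_g$ with
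$0 \leq \bt_g \leq \rho_g \bt$ such that
$\sum_{g \in K} \bt_g (g^{-1} v) \geq 5$ for $v \in W$. For $v \in W$ and $g \in K$
set
\[
\sigma (v, g^{-1} v)
 = \frac{\bt_g (g^{-1} v)}{\sum_{g' \in K} \bt_{g'} ((g')^{-1} v)},
\]
and let $\sigma$ vanish on all other pairs. Then $v \mapsto \sigma (v, g^{-1} v)$
is tame for each~$g$, and
\begin{equation}\label{Eq_Marg}
\sum_{w} \sigma (v, w) = 1 \quad (v \in W),
\qquad
\sum_{v} \sigma (v, w) \leq \tfrac{1}{5} \bt (w) \quad (w \in Z).
\end{equation}
Regard $\sigma$ as a weighted bipartite graph with \emph{sources} $v \in W$ and
\emph{targets} $w \in Z$. Take $s$ from Lemma~\ref{L_Local} for the set $K K^{-1}$,
with $R = | K |^2 + 1$ and $\dt = \frac{1}{10}$.

We modify $\sigma$ so that its support has no cycle with at most $s$ sources. Such
a cycle is determined by a starting source and by its \emph{shape}, the sequence of
elements of $K$ labelling its edges. There are finitely many shapes. Fix one, and
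partition $Z$ into finitely many tame sets so that cycles of this shape starting at
different points of one set are disjoint. Treat these sets in turn. For each cycle
of the given shape which starts in the current set and has only positive weights,
subtract the least weight of an odd numbered edge from all odd numbered edges, and
add it to all even numbered edges. This destroys the cycle, preserves tameness
and~(\ref{Eq_Marg}), and does not enlarge the support. Doing so for every shape
completes the modification.

Define an operator $c$ on $\ell^2 (Z)$ by $c (w, v) = \sigma (v, w)^{1/2}$. Then
$\| c \| \leq | K |$, $c = c 1_W$, and $c = \psi_1 c$. Let $\xi$ be supported on at
most $s$ sources. The edges at these sources form a forest. Root each of its
components at a target, and write $c \xi = \ell_1 \xi + \ell_2 \xi$, where $\ell_1$
uses the edges from sources to their children and $\ell_2$ uses the edges from
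sources to their parents. The columns of $\ell_1$ have disjoint supports, and each
edge has weight at most $\frac{1}{5}$, so
$\| \ell_1 \xi \|^2 \geq \frac{4}{5} \| \xi \|^2$. Each source has one parent, so
(\ref{Eq_Marg}) and the Cauchy--Schwarz inequality give
$\| \ell_2 \xi \|^2 \leq \frac{1}{5} \| \xi \|^2$. Hence
$\| c \xi \|^2 \geq \frac{1}{5} \| \xi \|^2$. Lemma~\ref{L_Local}, applied to
$c^* c - \frac{1}{5} 1_W$, now shows that
$\| c \xi \|^2 \geq \frac{1}{10} \| \xi \|^2$ for all $\xi \in \ell^2 (W)$.

The coefficients of $c$ are locally constant off a thin set. By
Lemma~\ref{L_Thin}(\ref{I_Thin}), there is $\psi_2 \precsim h_2$ equal to~$1$ near
this set, and then $y = c (1 - \psi_2)$ is in $C (Z) \rt G$. Choose $\psi$ equal
to~$1$ near $C$ and supported in~$W$. Since $c = \psi_1 y + c \psi_2$, we get
\[
\tfrac{1}{10} \psi^2 \leq \psi c^* c \psi
 \leq 2 \psi y^* \psi_1^2 y \psi + 2 | K |^2 \psi \psi_2^2 \psi .
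\]
Therefore $\psi \precsim \psi_1 \oplus \psi_2 \precsim h$.
\end{proof}

\section{Building networks without short cycles}\label{Sec_Net}

In this section we use nonamenability to put on the orbits a graph of large,
nearly constant degree which has no short cycles. We must also exclude the cycles
it forms together with a prescribed finite subset of~$G$.

\begin{dfn}\label{D_Net}
Let $m \in \N$. We call the elements of $Z \times [m]$ \emph{points}, and the
elements of a second copy of this set \emph{hubs}. For a finite set $K \subset G$, a
\emph{network with range in~$K$} is a bipartite graph in which each edge joins a
point $(z, i)$ to a hub $(g z, i)$ with $g \in K$, and such that for each $g$ and $i$
the set of $z$ for which this edge is present is tame.

Let $L \subset G$ be finite and symmetric, with $1 \in L$. Points $(y, i)$ and
$(z, j)$ are \emph{linked} if $y \in L z$. An \emph{$L$-cycle of length $t \geq 1$}
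consists of distinct hubs $q_1, \ldots, q_t$ and, for each~$j$, two distinct
neighbors $v_j$ and $w_j$ of~$q_j$, such that $w_j$ is linked to $v_{j + 1}$ for all
$j$ modulo~$t$.
\end{dfn}

An ordinary cycle is an $L$-cycle with $w_j = v_{j + 1}$ for all~$j$.

We first choose the edges at random, and then remove the randomness by the method
of conditional expectations~\cite{ES}, in the following form.

\begin{lem}\label{L_Derand}
Let $\nu$ be a probability measure on a finite set~$\Sigma$, let $F \subset G$ be
finite, and let $B \subset \Sigma^F$. There is a tame function
$\ph \colon Z \to \Sigma$ such that for all $\mu \in M_G (Z)$ we have
\[
\mu \bigl( \{ z \in Z \colon (\ph (g z))_{g \in F} \in B \} \bigr) \leq \nu^F (B).
\]
\end{lem}

\begin{proof}
Partition $Z$ into $F F^{-1}$-separated tame sets $Z_1, \ldots, Z_r$. Each set $F z$
meets each $Z_j$ at most once. We define $\ph$ on these sets in turn. Once $\ph$ is
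defined on $Z_1 \cup \cdots \cup Z_j$, let $p_j (z)$ be the probability that
$(\ph (g z))_{g \in F} \in B$ when the missing values are chosen independently
according to~$\nu$. Thus $p_0$ is the constant $\nu^F (B)$, and $p_r$ is the
characteristic function of the set in the statement.

For $y \in Z_j$ and $g \in F$, the number $p_j (g^{-1} y)$ depends on $\ph |_{Z_j}$
only through $\ph (y)$, and its $\nu$-average over this value is
$p_{j - 1} (g^{-1} y)$. So we may let $\ph (y)$ be the first element of $\Sigma$ for
which $\sum_{g \in F} (p_j - p_{j - 1}) (g^{-1} y) \leq 0$. This choice is tame. The
functions $p_j$ and $p_{j - 1}$ agree off the disjoint union of the sets
$g^{-1} Z_j$. Invariance of $\mu$ therefore gives
\[
\int (p_j - p_{j - 1}) \, d \mu
 = \int_{Z_j} \sum_{g \in F} (p_j - p_{j - 1}) (g^{-1} y) \, d \mu (y) \leq 0.
\]
Sum over~$j$.
\end{proof}

It is essential in the next statement that $K$ does not depend on~$t_0$.

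\begin{prp}\label{P_Net}
Suppose $G$ is not amenable. Let $m$ and $L$ be as in Definition~\ref{D_Net}, let
$\eta \in (0, \frac{1}{2})$, and let $\ep > 0$. For every sufficiently large
$k \in \N$ there is a finite set $K \subset G$ such that for every $t_0 \in \N$ there
is a network with range in~$K$ and with the following properties.
\begin{enumerate}
\item\label{I_Deg}
Each point has degree at most $(1 + \eta) k$. Each hub has degree~$0$ or degree in
$[k / 2, \, 2 k]$.
\item\label{I_Cyc}
There is no $L$-cycle of length at most~$t_0$.
\item\label{I_Def}
The tame set $W$ of those $z \in Z$ for which some point $(z, i)$ has degree less
than $(1 - \eta) k$ satisfies $\mu (W) < \ep$ for all $\mu \in M_G (Z)$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $k \geq 4 / \eta$ and $k > 200 m / (\eta^3 \ep)$. Choose $\rho > 0$ with
$m | L | k^2 \rho^2 \leq \frac{1}{2}$, take $P$ from
Theorem~\ref{T_Std}(\ref{I_Kes}), and let $K$ be its support. Then
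$k P (g) \leq k \rho \leq 1$ for all~$g$.

Consider one orbit, and join each point $(z, i)$ to each hub $(g z, i)$
independently, with probability $k P (g)$. Each degree has mean $k$ and variance at
most~$k$. Call an edge \emph{bad} if it is one of the $2 t$ edges of an $L$-cycle of
length $t \leq t_0$, or if the degree of one of its ends differs from $k$ by more
than $\eta k / 2$. Delete the bad edges. Then delete the remaining edges at each hub
whose degree has dropped below $k / 2$. The result satisfies (\ref{I_Deg})
and~(\ref{I_Cyc}).

We estimate the number of bad edges at a given point~$v$. The $2 t$ edges of an
$L$-cycle are distinct, so they are present independently. Therefore the expected
number of $L$-cycles of length $t$ with $v_1 = v$ is at most
\[
m^t k^{2 t} \bigl\langle \bigl( \ld (1_L) \ld (P)^2 \bigr)^t \dt_1, \, \dt_1 \bigr\rangle
 \leq \bigl( m | L | k^2 \rho^2 \bigr)^t \leq 2^{- t}.
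\]
After rotating and perhaps reversing a cycle, any one of its edges is the edge from
$v_1$ to~$q_1$. So the expected number of edges at $v$ which lie on $L$-cycles is at
most~$1$. Next, given that an edge is present, the degree of either end has mean in
$[k, k + 1]$ and variance at most~$k$. By Chebyshev's inequality, it differs from $k$
by more than $\eta k / 2$ with probability at most $16 / (\eta^2 k)$. Thus the
expected number of bad edges at $v$ is at most
$1 + 32 / \eta^2 \leq 33 / \eta^2$.

The construction is translation invariant. So, for fixed~$i$, the expected number
of bad edges is the same at a hub as at a point, and likewise for the expected number
of deleted edges. A hub which loses an edge in the second deletion originally had
degree at least $3 k / 4$. Hence it lost more than $k / 4$ edges in the first
deletion, and it loses fewer than $k / 2$ in the second. The expected total number of
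deleted edges at any vertex is thus at most $99 / \eta^2$. If $v$ ends with degree
less than $(1 - \eta) k$, then it started with degree less than $(1 - \eta / 2) k$ or
it lost more than $\eta k / 2$ edges. The probability of this is at most
\[
\frac{4}{\eta^2 k} + \frac{198}{\eta^3 k} \leq \frac{200}{\eta^3 k} < \frac{\ep}{m}.
\]

The initial graph is described by independent identically distributed labels, the
label of $z$ being the set of pairs $(g, i) \in K \times [m]$ for which $(z, i)$ is
joined to $(g z, i)$. There is a finite set $F$ such that the final edges at the
points $(z, i)$ are determined by the labels on $F z$. We have shown that the event
$z \in W$ has probability less than~$\ep$. Apply Lemma~\ref{L_Derand} to this event,
and perform the two deletions on the graph given by the resulting tame labelling.
\end{proof}

\section{From networks to radius of comparison}\label{Sec_Main}

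We first compare two elements whose diagonal entries are ordered, and then reduce
the general case to this one.

\begin{prp}\label{P_Diag}
Suppose $G$ is not amenable. Let $e, f \in M_m (A)$ be positive contractions such
that $E (e_{i i}) (x) < E (f_{i i}) (x)$ for all $i \in [m]$ and $x \in X$. Let
$a \in M_m (A)_{+}$ satisfy $e a = a$, and let $h \in C (X)_{+}$ be nonzero. Then
$a \precsim f \oplus h$.
\end{prp}

\begin{proof}
Define functions on $X \times [m]$ by $\af (v) = e (v, v)$ and $\bt (v) = f (v, v)$.
Choose $\theta, \omega \in (0, 1)$ with $\af \leq \theta \bt$ and $\bt \geq \omega$.
Choose $\eta \in (0, \frac{1}{4})$ so small that
\[
\gm = (1 - 4 \eta)^{1/2} - (\theta + 3 \eta)^{1/2} - \eta > 0,
\]
and set $\kappa = \gm^2 / (2 + 8 / \omega)$. There are a finite symmetric set
$L \ni 1$ and $e_0, f_0 \in M_m (A)$, with propagation in $L$ and with zero diagonal,
such that
\begin{equation}\label{Eq_Approx}
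\| e - \af - e_0 \| \leq \eta \omega / 8
\qquad \text{and} \qquad
\| f - \bt - f_0 \| \leq \eta \omega / 8.
\end{equation}
The entries of $e_0$ and $f_0$ have absolute value at most~$2$. Take $\ep$ from
Proposition~\ref{P_Small} for $h$ and~$m$. Fix $k$ large enough for
Proposition~\ref{P_Net}, and so large that
\begin{equation}\label{Eq_k}
\frac{46 m | L |}{\omega \sqrt{k}} \leq \eta,
\qquad
\frac{\sqrt{2 k} + 1}{k} \sqrt{\frac{2}{\omega}} \leq \eta,
\qquad
\Bigl( 1 - \eta - \frac{1}{k} \Bigr) \Bigl( 1 - \frac{2}{k \omega} \Bigr)
 \geq 1 - 2 \eta.
\end{equation}
Let $K$ be the set given by that proposition, and fix an enumeration of~$K$.

\emph{The operator.}
Consider a network with range in $K$ satisfying
Proposition~\ref{P_Net}(\ref{I_Deg}), and lift it along $\pi$ to $X \times [m]$. Let
$q$ be a hub of degree $n > 0$, with neighbors $v_1, \ldots, v_n$ listed according to
the enumeration of~$K$. Set
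\[
B_q = \frac{1}{k} \sum_{j = 1}^n \bt (v_j) \geq \frac{\omega}{2},
\qquad
c_q (v_j, v_l) = \frac{\exp (2 \pi i j l / n)}{k \sqrt{B_q}} \quad (j \neq l),
\]
and let all other entries of $c_q$ be zero. The Fourier matrix with unimodular
entries has norm $\sqrt{n}$, and removing its diagonal changes the norm by at
most~$1$. So $\| c_q \| \leq \eta$ by~(\ref{Eq_k}). Set $c = \sum_q c_q$. It has
propagation in $K^{-1} K$, and the Schur test gives
$\| c \| \leq 4 k (2 / \omega)^{1/2}$. Let $\chi$ be the projection onto
$\ell^2 (\pi^{-1} (W) \times [m])$, with $W$ defined as in
Proposition~\ref{P_Net}(\ref{I_Def}), and set
\[
T = c^* f c + \chi + (1 - e)^2.
\]

Approximate $f$ and $(1 - e)^2$ by selfadjoint elements of finite propagation. This
gives an operator within $\kappa / 4$ of~$T$ whose norm and propagation are bounded
independently of the network. By Lemma~\ref{L_Local}, there is $s$, independent of the
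network, such that $T \geq \kappa / 4$ provided that
\begin{equation}\label{Eq_Goal}
\langle T \xi, \xi \rangle \geq \kappa \| \xi \|^2
\quad \text{for all $\xi$ supported on at most $s m$ points.}
\end{equation}
Now fix the network given by Proposition~\ref{P_Net} with $t_0 = 2 k s m$. We
prove~(\ref{Eq_Goal}).

\emph{Decomposition along a forest.}
Let $\xi$ be as in~(\ref{Eq_Goal}), and let $Q$ be the set of hubs adjacent to its
support. Then $| Q | \leq t_0$, so the edges at the hubs in $Q$ form a forest. Root
each component at a point. Each $q \in Q$ has a parent $p (q)$, and its other
neighbors are its children. Each point is a child of at most one hub. Split each
$c_q$ into the column at $p (q)$, the row at $p (q)$, and the block indexed by the
children. Summing over $q \in Q$ gives
\[
c \xi = (\ell_1 + \ell_2^* + r) \xi.
\]
The operator $r$ is an orthogonal direct sum of compressions of the $c_q$, so
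$\| r \| \leq \eta$. Let $\ell$ be $\ell_1$ or~$\ell_2$. Then $\ell \dt_v$ is supported
on the children of the hubs $q$ with $p (q) = v$, and on the children of $q$ it has
absolute value $1 / (k \sqrt{B_q})$. In particular, the columns of $\ell$ have
disjoint supports, and $\| \ell \|^2 \leq 8 / \omega$.

It follows that $\ell_1^* \bt \ell_1$ is diagonal, with entry at $v$ equal to
\[
\sum_{q \colon p (q) = v} \frac{1}{k} \Bigl( 1 - \frac{\bt (v)}{k B_q} \Bigr).
\]
If $v$ is in the support of $(1 - \chi) \xi$, this sum has at least $(1 - \eta) k - 1$
terms, so by~(\ref{Eq_k}) it is at least $1 - 2 \eta$. Similarly
$\ell_2^* \af \ell_2$ is diagonal, and, since $\af \leq \theta \bt$, each of its
entries is a sum of at most $(1 + \eta) k$ terms, each at most $\theta / k$. Thus
\begin{equation}\label{Eq_Diag}
\langle \bt \ell_1 \xi, \ell_1 \xi \rangle \geq (1 - 2 \eta) \| (1 - \chi) \xi \|^2
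\qquad \text{and} \qquad
\ell_2^* \af \ell_2 \leq (1 + \eta) \theta.
\end{equation}

\emph{The off diagonal terms.}
We claim that if $t$ is $e_0$ or~$f_0$, and $\ell$ is $\ell_1$ or~$\ell_2$, then
\begin{equation}\label{Eq_Off}
| \langle t \ell \zeta, \ell \zeta \rangle | \leq \eta \| \zeta \|^2
\end{equation}
for all~$\zeta$. For $q \in Q$ set $\zeta' (q) = | \zeta (p (q)) |$, so that
$\| \zeta' \|^2 \leq 2 k \| \zeta \|^2$. If $v$ is a child of a hub, call that hub
$q (v)$. Then $| (\ell \zeta) (v) | \leq k^{-1} (2 / \omega)^{1/2} \zeta' (q (v))$,
and $\ell \zeta$ vanishes at all other points. Hence
\[
| \langle t \ell \zeta, \ell \zeta \rangle |
 \leq \frac{8}{\omega k^2} \sum_{\{ v, w \}} \zeta' (q (v)) \, \zeta' (q (w)),
\]
the sum being over unordered pairs of distinct linked children. Each point is linked
to at most $m | L |$ points, so these pairs can be divided into at most $2 m | L |$
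matchings.

For one matching, form the multigraph on $Q$ with an edge from $q (v)$ to $q (w)$ for
each of its pairs $\{ v, w \}$. Distinct pairs are disjoint. So a cycle in this
multigraph, including a loop or a double edge, would be an $L$-cycle of length at most
$| Q | \leq t_0$. The multigraph is therefore a forest, and its degrees are at
most~$2 k$. Rooting it and applying the Cauchy--Schwarz inequality, we see that the
matching contributes at most
$(2 k)^{1/2} \| \zeta' \|^2 \leq (2 k)^{3/2} \| \zeta \|^2$ to the sum. Since
$16 \cdot 2^{3/2} < 46$, the claim follows from~(\ref{Eq_k}).

\emph{The lower bound.}
Combining (\ref{Eq_Approx}), (\ref{Eq_Diag}), (\ref{Eq_Off}), and
$\| \ell \|^2 \leq 8 / \omega$, we get
\[
\| f^{1/2} \ell_1 \xi \|^2 \geq (1 - 4 \eta) \| \xi \|^2 - \| \chi \xi \|^2
\qquad \text{and} \qquad
\| e^{1/2} \ell_2 \|^2 \leq \theta + 3 \eta.
\]
The second inequality implies
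\[
\| \ell_2^* \xi \|
 \leq (\theta + 3 \eta)^{1/2} \| \xi \| + (8 / \omega)^{1/2} \| (1 - e) \xi \|.
\]
Since
$\| f^{1/2} c \xi \| \geq \| f^{1/2} \ell_1 \xi \| - \| \ell_2^* \xi \| - \| r \xi \|$,
it follows that
\[
\gm \| \xi \|
 \leq \| f^{1/2} c \xi \| + \| \chi \xi \| + (8 / \omega)^{1/2} \| (1 - e) \xi \|.
\]
The Cauchy--Schwarz inequality now gives~(\ref{Eq_Goal}). So $T \geq \kappa / 4$.

\emph{Continuity.}
Write $c = \sum_{g \in K^{-1} K} u_g c^{(g)}$ with bounded functions
$c^{(g)} \colon X \to M_m$. The network is tame and $\bt$ is continuous, so there is a
thin set $C \subset Z$ such that these functions are continuous off $\pi^{-1} (C)$. We
have $\mu (\overline{W} \cup C) = \mu (W) < \ep$ for all $\mu \in M_G (Z)$. Take $\psi$
from Proposition~\ref{P_Small} for the set $\overline{W} \cup C$. Then
$y = c (1 - \psi)$ is in $M_m (A)$ and $\chi \leq \psi^2$. Therefore
\[
\kappa / 4 \leq T \leq 2 y^* f y + (2 \| c \|^2 + 1) \psi^2 + (1 - e)^2.
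\]
The right hand side is in $M_m (A)$. Multiply on both sides by $a^{1/2}$ and use
$(1 - e) a^{1/2} = 0$. The result is
$a \precsim f \oplus (\psi \otimes 1_m) \precsim f \oplus h$.
\end{proof}

\begin{prp}\label{P_Trace}
Suppose $G$ is not amenable. Let $e, f \in M_{\I} (A)$ be positive contractions with
$f \neq 0$ and $\tau_{\mu} (e) < \tau_{\mu} (f)$ for all $\mu \in M_G (X)$. Let
$a \in M_{\I} (A)_{+}$ satisfy $e a = a$, and let $h \in C (X)_{+}$ be nonzero. Then
$a \precsim f \oplus h$.
\end{prp}

\begin{proof}
Say $a, e, f \in M_n (A)$. Set $\af_i = E (e_{i i})$ and $\af = \sum_i \af_i$. Apply
Lemma~\ref{L_Transport} to $\af$ and the nonzero function $\sum_j E (f_{j j})$. The
column $J = (u_g \rho_g^{1/2} \otimes 1_n)_{g \in K}$ is an isometry. Replace $f$ by
the equivalent element $J f J^* \in M_{n'} (A)$, where $n' = n | K |$. With
$\bt_j = E (f_{j j})$ and $\bt = \sum_j \bt_j$, we now have $\af < \bt$ everywhere.

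Set $\af_i' = \af_i + (\bt - \af) / n$, so that $\af_i' > \af_i$ and
$\sum_i \af_i' = \bt$. Set $m = n n'$ and identify $[m]$ with $[n] \times [n']$. Define
isometries $V_1 \colon A^n \to A^m$ and $V_2 \colon A^{n'} \to A^m$ by
\[
(V_1 \xi)_{(i, j)} = (\bt_j / \bt)^{1/2} \xi_i
\qquad \text{and} \qquad
(V_2 \xi)_{(i, j)} = (\af_i' / \bt)^{1/2} \xi_j.
\]
The diagonal entries of $V_1 e V_1^*$ and $V_2 f V_2^*$ at the index $(i, j)$ have
expectations $\af_i \bt_j / \bt$ and $\af_i' \bt_j / \bt$.

These may both vanish at some points, so we make one more adjustment. Split $h$ into
$h_1$ and~$h_2$. Choose a finite set $M$ with $\sum_{g \in M} h_1 \circ g > 0$
everywhere, and set $w = \sum_{g \in M} u_g$. Then
$E (w^* h_1 w) = \sum_{g \in M} h_1 \circ g$. Let $p \in M_m (A)_{+}$ be the
contraction all of whose entries are the same small positive multiple of $w^* h_1 w$.
Then $p \precsim h_1$, and the diagonal entries of $p$ have strictly positive
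expectations. Choose $\dt \in (0, 1)$ with $(1 - \dt) \af_i' \geq \af_i$ for all~$i$.
Proposition~\ref{P_Diag} applies to $V_1 e V_1^*$, $V_1 a V_1^*$, and
$f' = (1 - \dt) V_2 f V_2^* + \dt p$. It gives
\[
a \precsim f' \oplus h_2 \precsim f \oplus h_1 \oplus h_2 \precsim f \oplus h.
\qedhere
\]
\end{proof}

\begin{thm}\label{T_Main}
Let $G$ be a countable exact nonamenable group. Let $G$ act minimally on a compact
metrizable space~$X$, and suppose that the action has a free finite dimensional
factor. Let $a, b \in M_{\I} (C (X) \rt G)_{+}$ satisfy $b \neq 0$ and
$d_{\mu} (a) < d_{\mu} (b)$ for all $\mu \in M_G (X)$. Then $a \precsim b$.
\end{thm}

\begin{proof}
For $\dt > 0$ set $\ph_{\dt} (t) = \min (1, t / \dt)$. Let $\ep > 0$ and set
$e = \ph_{\ep} (a)$. Then $e (a - \ep)_{+} = (a - \ep)_{+}$ and
$\tau_{\mu} (e) < d_{\mu} (b)$ for all $\mu \in M_G (X)$. By compactness of $M_G (X)$,
there are $\dt, \gm > 0$ such that
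$\tau_{\mu} (\ph_{\dt} (b)) > \tau_{\mu} (e) + 2 \gm$ for all~$\mu$.

We first find a small function below~$b$. Let $b_0$ be a nonzero diagonal entry
of~$b$, scaled so that $\| E (b_0) \| = 1$. Choose a continuous function
$\phi \colon X \to [0, 1]$ which is $1$ at a point where $E (b_0) = 1$ and has
$S$-separated support. If the finite set $S$ is large enough, then
$\| \phi b_0 \phi - \phi^2 E (b_0) \| < \frac{1}{2}$, and the support of $\phi$ has
measure less than $\gm$ for all $\mu \in M_G (X)$. So
$(\phi^2 E (b_0) - \frac{1}{2})_{+}$ is nonzero and is Cuntz subequivalent to~$b$.
Cutting down and rescaling, we obtain $w$ of norm~$1$ such that $w^* w \in C (X)$,
$d_{\mu} (w^* w) < \gm$ for all~$\mu$, and $w w^*$ is in the hereditary subalgebra
generated by~$b$.

Set $p = \ph_{1/2} (w w^*)$ and $f_0 = (1 - p) \ph_{\dt} (b) (1 - p)$. The elements
$f_0$ and $(w w^* - \frac{1}{2})_{+}$ are orthogonal and lie in this hereditary
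subalgebra. Split the nonzero function $(w^* w - \frac{1}{2})_{+}$ into $h_1$
and~$h_2$. Then $f_0 \oplus h_1 \oplus h_2 \precsim b$. Also
\[
\tau_{\mu} (f_0) \geq \tau_{\mu} (\ph_{\dt} (b)) - 2 \tau_{\mu} (p) > \tau_{\mu} (e)
\]
for all~$\mu$. Proposition~\ref{P_Trace}, with $f = f_0 \oplus h_1$ and $h = h_2$, gives
$(a - \ep)_{+} \precsim b$. Since $\ep$ is arbitrary, $a \precsim b$.
\end{proof}

Recall that a C*-algebra is \emph{pure} if its Cuntz semigroup is almost unperforated
and almost divisible. For divisibility we need a supply of ranks.

\begin{lem}\label{L_Rank}
For $\ph \in C (X)_{+}$ and $\dt > 0$, there is $c \in M_{\I} (C (X))_{+}$ such that
$\bigl| d_{\mu} (c) - \int \ph \, d \mu \bigr| < \dt$ for all $\mu \in M_G (X)$.
\end{lem}

\begin{proof}
Taking direct sums, we may assume $\ph \leq 1$. Choose a finite set $F \ni 1$ with
$| F | > 1 / \dt$, and enumerate $F^{-1} F$. A greedy choice along a partition into
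$F^{-1} F$-separated tame sets gives a tame set $Y \subset Z$ such that the sets $F y$,
for $y \in Y$, are disjoint and $F^{-1} F Y = Z$. Add each remaining $z \in Z$ to the
set $F g^{-1} z$, for the first $g \in F^{-1} F$ with $g^{-1} z \in Y$. This partitions
$Z$ into finite blocks, each ordered by the enumeration. Lift the blocks to~$X$.

For $x \in X$, let $n (x) \geq | F |$ be the size of its block, let $j (x)$ be its
position in the block, and let $\overline{\ph} (x)$ be the average of $\ph$ over the
block. These functions are continuous off $\pi^{-1} (C)$ for some nonempty thin
set~$C$. So
\[
c (x) = \operatorname{dist} (\pi (x), C) \,
  \bigl( \overline{\ph} (x) - j (x) / n (x) \bigr)_{+}
\]
is continuous. In each block, the proportion of points with $\overline{\ph} > j / n$ is
within $1 / | F |$ of~$\overline{\ph}$. Averaging over blocks preserves integrals with
respect to invariant measures, and $\pi^{-1} (C)$ is null. The result follows.
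\end{proof}

\begin{cor}\label{C_Pure}
Under the hypotheses of Theorem~\ref{T_Main}, the algebra $A = C (X) \rt G$ is pure. If
there is no invariant probability measure on~$X$, then $A$ is purely infinite.
Otherwise $\rc (A) = 0$ and $A$ has stable rank one.
\end{cor}

\begin{proof}
If $M_G (X) = \varnothing$, Theorem~\ref{T_Main} says that all nonzero positive
matrices over $A$ are Cuntz equivalent. So $A$ is purely infinite, and hence pure.

Suppose $M_G (X) \neq \varnothing$. Then $A$ is simple and stably finite, and
Theorem~\ref{T_Main} gives strict comparison. Thus $\rc (A) = 0$ and the Cuntz semigroup
is almost unperforated. Let $b \in M_{\I} (A)_{+}$ be nonzero, let $\ep > 0$, and let
$k \in \N$. Set $f = \ph_{\ep} (b)$, with $\ph_{\ep}$ as in the proof of
Theorem~\ref{T_Main}. The numbers $\tau_{\mu} (f)$ are bounded away from zero. Applying
Lemma~\ref{L_Rank} to $(k + \frac{1}{2})^{-1} \sum_i E (f_{i i})$ gives $c$ with
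$k d_{\mu} (c) < \tau_{\mu} (f) < (k + 1) d_{\mu} (c)$ for all~$\mu$. Since
$d_{\mu} ((b - \ep)_{+}) \leq \tau_{\mu} (f) \leq d_{\mu} (b)$, we get
$c \otimes 1_k \precsim b$ and $(b - \ep)_{+} \precsim c \otimes 1_{k + 1}$. This is
almost divisibility. Finally, Lin~\cite{Lin} proved that a separable simple stably
finite pure C*-algebra has stable rank one.
\end{proof}

For the last three items, $G$ is any countably infinite group. By~\cite{Elek}, it has a
free minimal action on the Cantor set which preserves a probability measure. Let $Z$ be
such a system.

\begin{rmk}\label{R_Min}
Minimality cannot be omitted from Theorem~\ref{T_Main}. Let $X = (\C P^N)^G \times Z$,
with the shift action on the first factor, and let $p \in M_{N + 1} (C (X))$ be the
tautological rank one projection in the coordinate $1 \in G$. Set $b = p \otimes 1_N$.
If $1 \precsim b$, there is a column $y = \sum_{g \in K} u_g y_g$, with $K$ finite, such
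that $y^* b y \geq \frac{1}{2}$. Applying $E$ shows that
$x \mapsto (b (g x) y_g (x))_{g \in K}$ vanishes nowhere. Its restriction to a copy of
$(\C P^N)^K$ is a section of the sum of $N$ copies of each of the $| K |$ tautological
line bundles. This bundle has nonzero Euler class, a contradiction. So
$\rc (C (X) \rt G) \geq N - 1$.
\end{rmk}

\begin{exa}\label{E_Holes}
We give a version of the construction of~\cite{GK} for arbitrary groups. Let $d \in \N$
and $I = [0, 1]^d$, and let $F_1 \subset F_2 \subset \cdots$ be finite sets containing
$1$ with union~$G$. We construct clopen sets
$\varnothing = H_0 \subset H_1 \subset \cdots$ in $Z$ and a locally constant function
$\ph$ from $H = \bigcup_n H_n$ to~$I$.

At step~$n$, partition $Z$ into nonempty clopen sets $D$ of diameter less than $1 / n$
such that, for $g \in F_n$, either $g D \cap H_{n - 1} = \varnothing$ or $g D$ is a subset
of $H_{n - 1}$ on which $\ph$ is constant. For each $D$ and each $p$ in a finite
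$(1 / n)$-dense subset of $I^{F_n}$, choose a nonempty clopen set $B_{D, p} \subset D$. By
taking small neighborhoods of points in distinct orbits, arrange that all the sets
$g B_{D, p}$, for $g \in F_n$, are disjoint, and that their union has measure at most
$2^{- n - 1}$ for every invariant measure. Whenever $g D \cap H_{n - 1} = \varnothing$,
put $g B_{D, p}$ in $H_n$ and set $\ph = p (g)$ on it.

The set $H$ is open and dense, and $\mu (H) \leq \frac{1}{2}$ for all $\mu \in M_G (Z)$.
Let $X \subset Z \times I^G$ be the closure of the set of points
$(z, (\ph (g z))_{g \in G})$ with $G z \subset H$. The fibers of $X$ over these $z$ are
single points, so $X$ is minimal. By construction, $X$ contains every pair $(z, y)$ such
that $y_g = \ph (g z)$ whenever $g z \in H$. Setting the other coordinates equal to~$0$
lifts invariant measures from $Z$ to~$X$. For each finite $F \subset G$, some $z$ satisfies
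$g z \notin H$ for at least half of the elements $g \in F$, and these coordinates vary
independently in the fiber over~$z$. If $G$ is amenable, Lebesgue's covering theorem
therefore gives $\mdim (X, G) \geq d / 2$.
\end{exa}

\begin{cor}\label{C_Formula}
Let $G$ be a countably infinite exact group. Then~(\ref{Eq_Formula}) holds for every
minimal action of $G$ on a compact metrizable space which has an invariant probability
measure and a free finite dimensional factor. Moreover, $G$ is amenable if and only if
$\rc (C (X) \rt G) > 0$ for some such action.
\end{cor}

\begin{proof}
The nonamenable case is Corollary~\ref{C_Pure}. If $G$ is amenable, the factor is almost
finite by Theorem~E of~\cite{GlL}, so it has the uniform Rokhlin property and dynamical
comparison~\cite{KS}. The conjunction of these properties passes to
extensions~\cite{Nar}, and dynamical comparison implies Cuntz comparison of open sets.
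Theorem~1.2 of~\cite{EN26} then gives~(\ref{Eq_PT}). The last statement follows from
Example~\ref{E_Holes}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKP} T.~Amrutam, D.~Gao, S.~Kunnawalkam Elayavalli, and G.~Patchell,
\emph{Strict comparison in reduced group C*-algebras}, Invent. Math. (2025).

\bibitem{Bell} J.~Bell, \emph{Selfless nonnuclear crossed products}, arXiv:2609.34011.

\bibitem{BP} P.~Boldrini and A.~Prasad, \emph{Topologically free minimal actions without
dynamical comparison}, arXiv:2607.01896.

\bibitem{BKS} M.~Bowen, G.~Kun, and M.~Sabok, \emph{Perfect matchings in hyperfinite
graphings}, arXiv:2106.01988.

\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{C*-Algebras and Finite-Dimensional
Approximations}, Amer. Math. Soc., 2008.

\bibitem{Elek} G.~Elek, \emph{Free minimal actions of countable groups with invariant
probability measures}, Ergodic Theory Dynam. Systems \textbf{41} (2021).

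\bibitem{EN13} G.~A.~Elliott and Z.~Niu, \emph{On the radius of comparison of a
commutative C*-algebra}, Canad. Math. Bull. \textbf{56} (2013).

\bibitem{EN26} G.~A.~Elliott and Z.~Niu, \emph{Mean dimension and radius of comparison},
arXiv:2610.11143.

\bibitem{Eng} R.~Engelking, \emph{Dimension Theory}, North-Holland, 1978.

\bibitem{ES} P.~Erd\H{o}s and J.~L.~Selfridge, \emph{On a combinatorial game},
J. Combin. Theory Ser. A \textbf{14} (1973).

\bibitem{GL} D.~Gaboriau and R.~Lyons, \emph{A measurable-group-theoretic solution to
von Neumann's problem}, Invent. Math. \textbf{177} (2009).

\bibitem{GGKN} E.~Gardella, S.~Geffen, J.~Kranz, and P.~Naryshkin, \emph{Classifiability
of crossed products by nonamenable groups}, J. Reine Angew. Math. \textbf{797} (2023).

\bibitem{GK} J.~Giol and D.~Kerr, \emph{Subshifts and perforation},
J. Reine Angew. Math. \textbf{639} (2010).

\bibitem{GlL} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness for actions
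of amenable groups}, arXiv:2609.23702.

\bibitem{Haa} U.~Haagerup, \emph{Quasitraces on exact C*-algebras are traces},
C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

\bibitem{HP} I.~Hirshberg and N.~C.~Phillips, \emph{Radius of comparison and mean
cohomological independence dimension}, Adv. Math. \textbf{406} (2022).

\bibitem{KS} D.~Kerr and G.~Szab\'o, \emph{Almost finiteness and the small boundary
property}, Comm. Math. Phys. \textbf{374} (2020).

\bibitem{Kes} H.~Kesten, \emph{Full Banach mean values on countable groups},
Math. Scand. \textbf{7} (1959).

\bibitem{Li} H.~Li, \emph{Sofic mean dimension}, Adv. Math. \textbf{244} (2013).

\bibitem{Lin} H.~Lin, \emph{Strict comparison and stable rank one},
J. Funct. Anal. \textbf{289} (2025).

\bibitem{Nar} P.~Naryshkin, \emph{URP, comparison, mean dimension, and sharp shift
embeddability}, arXiv:2410.01757.

\bibitem{Niu} Z.~Niu, \emph{Comparison radius and mean topological dimension: Rokhlin
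property, comparison of open sets, and subhomogeneous C*-algebras},
J. Anal. Math. \textbf{146} (2022).

\bibitem{OAI} OpenAI, \emph{Radius of comparison equals half the mean dimension},
preprint, September 2026.

\bibitem{Oz00} N.~Ozawa, \emph{Amenable actions and exactness for discrete groups},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000).

\bibitem{Oz25} N.~Ozawa, \emph{Proximality and selflessness for group C*-algebras},
preprint, 2025.

\bibitem{Phl} N.~C.~Phillips, \emph{The radius of comparison of $C (X)$},
arXiv:2309.08786.

\bibitem{Rob} L.~Robert, \emph{Selfless C*-algebras}, Adv. Math. (2025).

\bibitem{Ror} M.~R{\o}rdam, \emph{On the structure of simple C*-algebras tensored with a
UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992).

\bibitem{Sak} H.~Sako, \emph{Property A and the operator norm localization property for
discrete metric spaces}, J. Reine Angew. Math. \textbf{690} (2014).

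\bibitem{Sz} G.~Szab\'o, \emph{The Rokhlin dimension of topological $\Z^m$-actions},
Proc. Lond. Math. Soc. \textbf{110} (2015).

\bibitem{Tms} A.~S.~Toms, \emph{Flat dimension growth for C*-algebras},
J. Funct. Anal. \textbf{238} (2006).

\bibitem{Wil} R.~Willett, \emph{Property A and graphs with large girth},
J. Topol. Anal. \textbf{3} (2011).

\end{thebibliography}

\end{document}
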